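\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diver}{div}
\numberwithin{equation}{section}

\title[Global attraction for the magnetic NLS]{Global attraction to solitary waves and scattering for the energy-critical NLS with large magnetic and generic electric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing quintic Schr\"odinger equation on $\R^3$ with a smooth, compactly supported magnetic potential of arbitrary size. For a residual set of Schwartz electric potentials we prove that every $H^1$-solution converges to the set of solitary waves, and that it scatters when the linear Hamiltonian is coercive. No smallness, symmetry or repulsivity is assumed, and the number of bound states is arbitrary. We construct small perturbations of the potential that confine the time spectrum of every non-radiating solution to a half-line. We then classify such solutions by studying their zeros in complex time.
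\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this work is the long-time behaviour of the solutions to the defocusing, energy-critical Schr\"odinger equation
\begin{equation}\label{NLS}
\ii\,\partial_tu=Hu+|u|^4u,\qquad H:=-(\nabla-\ii A)^2+V,
\end{equation}
where $t\in\R$, $x\in\R^3$, and $A$ and $V$ are given magnetic and electric potentials.

For $V=0$, this is the top power in the family of magnetic equations for which Antonelli, Michelangeli and Scandone \cite{AMS} constructed global weak solutions. They contrast the case $A=0$, where both well-posedness and scattering are understood, with the magnetic case, where much less is known. We address the long-time part of that gap, for smooth static potentials of any size.

Without potentials, every finite energy solution scatters \cite{CKSTT}. With potentials, large data scattering for equations of this kind has been obtained when a Morawetz or virial inequality survives. This is so if $V$ is repulsive \cite{Hong}, or if the trapping component of the magnetic field is small \cite{CCL}; see \cite{FMSWZ} for a damped equation. For general potentials no such inequality is available.

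When $H$ has negative spectrum, scattering fails because of the \emph{solitary waves} $e^{-\ii\omega t}Q(x)$, where
\begin{equation}\label{Q}
HQ+|Q|^4Q=\omega Q,\qquad Q\in H^1(\R^3),\quad\omega\leqslant0.
\end{equation}
The soliton resolution conjecture, and Komech's global attractor conjecture (see \cite{KKo}), predict that for a generic equation nothing else stays localised. In particular there should be no breathers and no chaotic bound states.

This is known for small solutions under Fermi golden rule conditions \cite{SW,CM}, a mechanism that goes back to \cite{Sigal}. For large solutions it is known in models whose non-linearity is concentrated at a point \cite{KK}, and for the radial defocusing wave equation with a potential \cite{JLX}. For Schr\"odinger equations such as \eqref{NLS}, the large data results isolate a localised part of the solution without identifying it \cite{T07,LS}. For instance, Tao \cite{T08} obtains a compact attractor for radial solutions in dimension at least $11$.

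We identify the attractor of \eqref{NLS} for generic $V$, with no symmetry assumption.

\begin{hyp}\label{hyp}
$A\in C_c^\infty(\R^3,\R^3)$ is fixed and arbitrary. We choose $R_A\geqslant1$ such that $A$ is supported in $\{|x|<R_A\}$.
\end{hyp}

Let $\mathcal S$ be the Fr\'echet space of real Schwartz functions on $\R^3$. By a solution we always mean one in $C_tH^1_x\cap L^{10}_{t,\mathrm{loc}}L^{10}_x$. Every datum in $H^1$ has a unique global solution (Proposition \ref{gwp}), which is bounded in $H^1$ by the conservation of mass and energy.

\begin{theorem}[Global attraction to solitary waves]\label{main}
Under Assumption \ref{hyp} there is a dense $G_\delta$ set $\mathcal G_A\subset\mathcal S$ with the following property. Let $V\in\mathcal G_A$, let $u$ be any solution to \eqref{NLS}, and let $\mathcal B$ be the set of solutions $Q$ to \eqref{Q}, zero included, with $\|Q\|_{H^1}\leqslant\sup_t\|u(t)\|_{H^1}$. Then
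\[
\lim_{t\to\pm\infty}\ \inf_{Q\in\mathcal B}\|u(t)-Q\|_{L^p(\R^3)}=0,\qquad 2<p\leqslant6 .
\]
\end{theorem}

\begin{theorem}[Scattering]\label{scat}
Let $V\in\mathcal G_A$, and assume that $\la Hf,f\ra\geqslant c\|\nabla f\|_{2}^2$ on $H^1$ for some $c>0$. Then for every solution $u$ to \eqref{NLS} there are $u_\pm\in H^1$ such that $\|u(t)-e^{-\ii tH}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{theorem}

The coercivity condition is open in $V$, and it holds for all $V\geqslant0$ by the diamagnetic inequality. Thus, however large the magnetic field is, a generic small electric potential makes all solutions scatter. To our knowledge, Theorem \ref{main} is the first result of its kind for large solutions of a non-integrable Schr\"odinger equation whose non-linearity acts on the whole space.

Let us also say what is not proved. We do not decide whether a given potential, such as $V=0$, belongs to $\mathcal G_A$. When solitary waves exist, we show that $u-Q$ disperses, but not that it is asymptotic to a free wave, nor that a single profile is selected.

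We now describe the proof. Limits of time translates of a solution are \emph{non-radiating}: they exchange nothing with spatial infinity. The potentials that admit a non-radiating solution at a given distance from the solitary waves form a closed set. By Baire's theorem it is therefore enough to find good perturbations of a given potential, and we are free to design them.

Outside a large ball, the component of angular degree $\ell$ of a non-radiating solution decays like $|x|^{-\ell}$, with good control of the constants in $\ell$. A tiny ripple of high degree in $V$ then radiates more, at that degree, than all other sources together, unless $u$ has no positive frequency $\omega$ where the ripple sits. Infinitely many ripples force $u$ to be holomorphic in the upper half-plane of time, for $x$ in an annulus. We add to $V$ a second small term with dense singularities, which restricts the complex zeros of $u$. In the limit of vanishing perturbations only solitary waves remain.

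The overall scheme (limit trajectories, confinement of their spectrum, non-linear rigidity) is that of Komech and Komech \cite{KK}. There the confinement comes from the linearity of the equation away from one point. The use of Duhamel's formula in both time directions is taken from Tao \cite{T07,T08}. The principle that singularities of a medium force radiation is known in linear scattering \cite{BPS,CV}, and the expansions of Section \ref{sec:zeros} are of Painlev\'e type \cite{WTC}.

Section \ref{sec:prel} contains the Cauchy theory and the notion of non-radiating solution. In Section \ref{sec:reg} we prove that such solutions are regular and decay. Section \ref{sec:sph} contains the linear estimate for spherical harmonics. In Section \ref{sec:conf} we construct the perturbations and confine the spectrum, and in Section \ref{sec:zeros} we study the complex zeros. The Theorems are proved in Section \ref{sec:proof}.

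\section{Preliminaries and notation}\label{sec:prel}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $r=|x|$, $\hat x=x/r$, and $P_N$ for radial Littlewood--Paley projections, $N\in2^{\mathbb Z}$. We set
\[
\|V\|_{(n)}:=\sum_{|\alpha|\leqslant n}\|\la x\ra^{2n}\partial^\alpha V\|_\infty,\qquad
\|u\|_{S(I)}:=\|u\|_{L^\infty(I,H^1)}+\|u\|_{L^2(I,W^{1,6})}.
\]
In Sections \ref{sec:prel} and \ref{sec:reg}, $V$ is real and $C^{10}$ with $\|V\|_{(10)}\leqslant\Lambda$, and solutions satisfy $\sup_t\|u(t)\|_{H^1}\leqslant E$. Implicit constants may depend on $A,\Lambda,E$.

\subsection{Known results}
Let $D:=\nabla-\ii A$ and $H_A:=-D^2$.

\smallskip\noindent(K1) There is $T_0>0$ such that $\|e^{-\ii tH_A}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$ for $0<|t|\leqslant T_0$ \cite{Yajima}. Hence all Strichartz estimates hold on bounded intervals \cite{KT}.

\smallskip\noindent(K2) The solutions to $\ii\partial_sU+\Delta U=|U|^4U$ with data in $\dot H^1$ are global, and $\|U\|_{L^{10}(\R^4)}\leqslant C(\|U(0)\|_{\dot H^1})$. Moreover, $e^{-\ii s\Delta}U(s)$ has limits in $\dot H^1$ as $s\to\pm\infty$ \cite{CKSTT}. If $\|e^{-\ii s\Delta}U(s)\|_{\dot H^1}$ is small for some $s\in[-\infty,\infty]$, it controls $\|U\|_{L^{10}}$, by the small data theory.

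\smallskip\noindent(K3) For $1<p<\infty$ one has $\|f\|_{3p}\lesssim\|\nabla f\|_p^{1/3}(\sup_NN^{-1/2}\|P_Nf\|_\infty)^{2/3}$ \cite{GMO}.

\smallskip\noindent(K4) For $\nu\geqslant\frac12$ and $y>0$, with absolute constants \cite[\S\S10.14, 10.19]{DLMF}, \cite{Kra},
\[
|J_\nu(y)|\lesssim\nu^{-1/3}\lesssim J_\nu(\nu),\qquad|J_\nu(y)|\lesssim|y^2-\nu^2|^{-1/4}.
\]
For $0<y\leqslant1$ one also has $0<J_\nu(\nu y)\leqslant J_\nu(\nu)\,y^\nu e^{\nu(1-y)}$.

\subsection{The Cauchy problem}
We shall use the following standard consequence of the Arzel\`a--Ascoli theorem. Let $u_n$ be solutions bounded in $S(I_n)$, let $t_n\in I_n$, and let $N_n\to\infty$. Along a subsequence,
\begin{equation}\label{resc}
N_n^{-1/2}u_n(t_n+N_n^{-2}s,\,x_n+N_n^{-1}y)\longrightarrow U(s,y)
\end{equation}
on the limit of the intervals $N_n^2(I_n-t_n)$. The convergence is weak in $\dot H^1$ for each $s$, and strong in $C_{\mathrm{loc}}L^2_{\mathrm{loc}}$. The potentials disappear in the limit, so $U$ is the restriction of a solution as in (K2).

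The next result is auxiliary. Its proof is a version of the concentration arguments used for perturbations of the quintic equation, as in \cite{Jao}.

\begin{proposition}\label{gwp}
Equation \eqref{NLS} has a unique global solution for every datum in $H^1$, and $\|u\|_{S(I)}\lesssim1$ whenever $|I|\leqslant1$.
\end{proposition}

\begin{proof}
One has $\ii\partial_tDu=H_ADu+G_1+G_2$ with $|G_1|\lesssim|u|+|Du|$ and $|G_2|\lesssim|u|^4|Du|$. By (K1) the usual local theory applies. Mass and energy are conserved, the solution continues as long as its $L^{10}_{t,x}$-norm is finite, and this norm controls $\|u\|_{S(I)}$ for $|I|\leqslant1$.

It is thus enough to bound the $L^{10}_{t,x}$-norm on intervals of a fixed small length. If this is impossible, then for every integer $J$ there are solutions $u_n$ on $[0,T_n]$, with $T_n\to0$, and partitions into $J$ intervals $I_n^j$ such that $\|u_n\|_{L^{10}(I^j_n\times\R^3)}=1$. We show that $J\lesssim1$.

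By Bernstein's inequality, the frequencies below $c|I_n^j|^{-1/2}$ contribute at most $\frac12$ to this norm. By (K3) with $p=\frac{10}3$, there are $t_n^j\in I_n^j$, $x_n^j$ and $N=N_n^j\gtrsim|I_n^j|^{-1/2}$ such that $|P_Nu_n(t_n^j,x_n^j)|\gtrsim N^{1/2}$. Since $|\partial_tP_Nu_n|\lesssim N^{5/2}$ and $|\nabla P_Nu_n|\lesssim N^{3/2}$, this lower bound persists on a cylinder of duration $cN^{-2}$ and radius $cN^{-1}$ contained in $I_n^j\times\R^3$.

Call $j,k$ equivalent if
\[
|\log(N_n^j/N_n^k)|+(N_n^j)^2|t_n^j-t_n^k|+N_n^j|x_n^j-x_n^k|
\]
is bounded. We may assume that it tends to infinity otherwise. Each class has a limit $U$ as in \eqref{resc}. Its members give disjoint time slabs, each carrying $L^{10}$-norm $\gtrsim1$ of $U$. By (K2), each class has $O(1)$ members.

Fix a representative of a class and drop its index. Let $s_-:=\lim(-N_n^2t_n)$ and $U_-:=\lim_{s\downarrow s_-}e^{-\ii s\Delta}U(s)$. By (K2), there is a Schwartz vector field $\varphi$ with $\|\varphi\|_2=1$ and $|\la\nabla U_-,\varphi\ra|\gtrsim1$. Put
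\[
\varphi_n:=N_n^{3/2}\varphi(N_n(\cdot-x_n)),\qquad\Psi_n(t):=e^{-\ii(t-t_n)H_A}\varphi_n .
\]
After rescaling, $\Psi_n$ converges to $e^{\ii s\Delta}\varphi$ in $L^2$ on bounded intervals. By (K1) and Sobolev's embedding,
\begin{equation}\label{ext}
\|\Psi_n(t)\|_{10/3}\lesssim_\varphi N_n^{3/5}\la N_n^2(t-t_n)\ra^{-3/5}.
\end{equation}

At $t=t_n+sN_n^{-2}$, the pairing $\la Du_n(t),\Psi_n(t)\ra$ tends to $\la\nabla U(s),e^{\ii s\Delta}\varphi\ra$. Its variation on $[0,t]$ is at most $CT_n+\|G_2\|_{L^{10/7}_{t,x}}\|\Psi_n\|_{L^{10/3}([0,t]\times\R^3)}$. By \eqref{ext}, this vanishes as $n\to\infty$ and then $s\downarrow s_-$. Hence $\la Du_n(0),\Psi_n(0)\ra\to\la\nabla U_-,\varphi\ra$.

For inequivalent $j,k$ we have $\la\Psi_n^j(0),\Psi_n^k(0)\ra=\la\varphi_n^j,\Psi_n^k(t_n^j)\ra\to0$. This follows from \eqref{ext} if the scales or the times separate (take $N_n^j\geqslant N_n^k$), and from the convergence to the free flow if only the centres do. By Bessel's inequality there are $O(1)$ classes.
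\end{proof}

\subsection{Non-radiating solutions}

\begin{definition}
A function $v\in L^\infty(\R,H^1)$ is \emph{non-radiating with source} $f$ if $f=(\ii\partial_t+\Delta)v\in L^\infty(\R,L^1)$ and $e^{-\ii t\Delta}v(t)\rightharpoonup0$ as $t\to\pm\infty$. We denote by $\K_E(V)$ the set of non-radiating solutions to \eqref{NLS} with $\sup_t\|u(t)\|_{H^1}\leqslant E$.
\end{definition}

For such $v$ and every Schwartz function $\psi$,
\begin{equation}\label{duh}
\la v(t),\psi\ra=\pm\,\ii\int_0^\infty\la f(t\pm s),e^{\pm\ii s\Delta}\psi\ra\,\ud s .
\end{equation}
The source $F=(H+\Delta)u+|u|^4u$ of any solution to \eqref{NLS} satisfies $\|F(t)\|_1\lesssim1$.

We consider two types of sequences of solutions:
\begin{itemize}
\item[(a)] $u_n\in\K_E(V_n)$, where $\|V_n\|_{(10)}\leqslant\Lambda$;
\item[(b)] $u_n=u(t_n+\cdot)$ for a fixed solution $u$ and $t_n\to+\infty$; here $V_n=V$.
\end{itemize}

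\begin{lemma}\label{comp}
Let $(u_n)_n$ be of type (a) or (b).
\begin{itemize}
\item[(i)] If $V_n\to V$ uniformly, a subsequence converges in $C_{\mathrm{loc}}L^2_{\mathrm{loc}}$ to an element of $\K_E(V)$.
\item[(ii)] If $|x_n|\to\infty$, then $u_n(0,x_n+\cdot)\rightharpoonup0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $x_n=0$ in (i). By Proposition \ref{gwp}, a subsequence of $u_n(\cdot,x_n+\cdot)$ converges to a solution $U$. In case (ii), $U$ solves the equation without potentials. Let $\psi_n:=\psi(\cdot-x_n)$. The free dispersive estimate gives
\[
|\la u_n(s),e^{\ii s\Delta}\psi_n\ra|\lesssim|s|^{-1/2}\|\psi\|_1+o(1)\qquad(n\to\infty).
\]
For type (a) this follows from \eqref{duh}. For type (b) it also shows that $e^{-\ii t\Delta}u(t)$ has a weak limit $u_+$. The boundary terms in Duhamel's formula are then the pairings of $u(0)$ and of $u_+$ with $e^{-\ii t_n\Delta}\psi_n\rightharpoonup0$. Thus $U$ is non-radiating. In case (ii), (K2) gives $U=0$.
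\end{proof}

\section{Regularity and decay of non-radiating solutions}\label{sec:reg}

\begin{proposition}\label{decay}
Every $u\in\K_E(V)$ satisfies $\sup_t\|u(t)\|_{C^{1/4}}\lesssim1$ and
\begin{equation}\label{symb}
|\partial_x^\alpha u(t,x)|\lesssim|x|^{-1-|\alpha|},\qquad|\alpha|\leqslant4,\quad|x|\geqslant2R_A .
\end{equation}
If $V\in C^k_c$ with $k\geqslant10$, the derivatives of $u$ in $(t,x)$ of order at most $\frac k2-1$ are bounded for $|x|\geqslant2R_A$.
\end{proposition}

\subsection{The radial gauge}
We remove the first order term of $H$ by the Poincar\'e gauge centred at the point of observation $x$. Set
\[
\Theta_x(y):=\int_0^1A(x+\theta(y-x))\cdot(y-x)\,\ud\theta,\qquad\widetilde A:=A-\nabla\Theta_x,
\]
and $Z_x:=|\widetilde A|^2-\ii\diver\widetilde A$. Then $\widetilde A(y)\cdot(y-x)=0$. For large $|y|$, the function $\Theta_x$ is homogeneous of degree zero in $y-x$.

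In the integral only a set of $\theta\lesssim\la x\ra/|y-x|$, of measure $\lesssim|y-x|^{-1}$, contributes. Therefore
\[
|\nabla\Theta_x|\lesssim1,\qquad|Z_x|+|\nabla Z_x|\lesssim\min\{1,\la x\ra/|y-x|\}^2 .
\]
If $|x|\geqslant2R_A$, then $Z_x$ is supported at distance at least $|x|/2$ from $x$, in a cone with vertex $x$ and aperture $O(|x|^{-1})$. In that case $\|Z_x\|_{H^1}\lesssim|x|^{1/2}$.

Let $\varphi$ be radial with $\widehat\varphi\in C_c^\infty(\R^3\setminus\{0\})$, let $N\geqslant1$, and put $K(s):=e^{\ii s\Delta}[N^3\varphi(N(\cdot-x))]$. Since $\widetilde A\cdot\nabla K=0$, every solution satisfies
\begin{equation}\label{gauge}
\frac{\ud}{\ud s}\la e^{-\ii\Theta_x}u(t+s),K(s)\ra=-\ii\,\la(|u|^4+V+Z_x)e^{-\ii\Theta_x}u(t+s),K(s)\ra .
\end{equation}
If $u\in\K_E(V)$, the pairing on the left vanishes as $s\to-\infty$. Indeed $e^{-\ii s\Delta}e^{\ii\Theta_x}K(s)$ converges in $L^2$, by the homogeneity of $\Theta_x$ and the large time asymptotics of the free flow.

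We can write $K=N^{-1}\diver K'$, where both $K$ and $K'$ obey
\begin{equation}\label{kernel}
\begin{gathered}
|K(s,y)|\lesssim N^3(1+N^2|s|+N|y-x|)^{-3/2},\\
\|K(s)\|_p\lesssim N^{3-\frac3p}\la N^2s\ra^{-\frac32+\frac3p},\qquad p\geqslant2 .
\end{gathered}
\end{equation}
Hence, taking suprema in time on the right,
\begin{equation}\label{three}
\int_\R|\la G(s),K(s)\ra|\,\ud s\lesssim\min\big\{N\|G\|_1,\ \la Nd\ra^{-1/2}\|\nabla G\|_1,\ N^{-1/4}\|\nabla G\|_{12/11}\big\},
\end{equation}
where $d$ is the distance from $x$ to the support of $G$.

It follows that the terms with $V$ and $Z_x$ contribute $O(N^{-1/4})$ to the integral of \eqref{gauge}, uniformly in $x$. Here we use the second bound for $Z_x$ when $|x|\geqslant2R_A$, and the third bound otherwise.

\begin{lemma}\label{bubble}
If $(u_n)_n$ is of type (a) or (b) and $N_n\to\infty$, then $N_n^{-1/2}\|P_{N_n}u_n(0)\|_\infty\to0$.
\end{lemma}

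\begin{proof}
Otherwise there are points $x_n$ for which the limit $U$ in \eqref{resc}, taken at time zero, is not zero. Fix $y$, $\varphi$ and $S>1$. Apply \eqref{gauge} to $u_n$ with $t=0$, $N=N_n$ and $x=x_n+y/N$, and multiply by $N^{-1/2}$. Integrate up to $s=-SN^{-2}$, starting from $-\infty$ for type (a) and from $-t_n$ for type (b).

The boundary term at $-t_n$ is $O(\|u(0)\|_{H^1})$, and also $O(t_n^{-3/2}\|u(0)\|_1)$. By density it tends to zero. The quintic term contributes $O(N^{-1/2})$ on $s<-1$, since it is bounded in $L^1$. On the remaining interval it contributes at most
\[
N^{-3/2}\|\nabla(e^{-\ii\Theta_x}|u_n|^4u_n)\|_{L^{10/7}([-1,0]\times\R^3)}\|K'\|_{L^{10/3}(\{|s|>SN^{-2}\})}\lesssim S^{-3/10},
\]
by Proposition \ref{gwp} and \eqref{kernel}.

Since $\Theta_x(x)=0$, in the limit we get $|\la e^{\ii S\Delta}U(-S),\varphi(\cdot-y)\ra|\lesssim S^{-3/10}$. As $y$ and $\varphi$ are arbitrary, the limit of $e^{-\ii s\Delta}U(s)$ at $-\infty$ vanishes. By (K2), $U=0$, a contradiction.
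\end{proof}

\begin{lemma}\label{holder}
If $u\in\K_E(V)$ and $N\geqslant1$, then $\|P_Nu\|_{L^\infty_{t,x}}\lesssim N^{-1/4}$.
\end{lemma}

\begin{proof}
In this proof $P_1$ stands for $P_{\leqslant1}$. Let $b_N:=\|P_Nu\|_{L^\infty_{t,x}}$ and $\epsilon_N:=N^{-1/2}b_N\lesssim1$. By Lemma \ref{bubble}, $\epsilon_N\to0$ uniformly in $u$ and $V$.

For $N>1$ choose $\varphi$ so that $\la u,K(0)\ra=P_Nu(x)$. Inserting the factor $e^{-\ii\Theta_x}$ changes this by $O(N^{-1/2})$. Split $|u|^4u$ into $|P_{\leqslant N}u|^4P_{\leqslant N}u$ and the rest, and apply to these the second and the first bound of \eqref{three}, respectively. This gives
\[
b_N\lesssim1+\sup_t\|P_{\leqslant N}u\|_8^4+N\sup_t\|P_{>N}u\|_5^5 .
\]
Since $\|P_Mu\|_2\lesssim M^{-1}$, we have $\|P_Mu\|_8^4\lesssim\epsilon_M^2b_M$ and $\|P_Mu\|_5^5\lesssim\epsilon_M^2b_M/M$.

For $\delta>0$, the quantity $\beta:=\sup_Nb_N/(N^{1/8}+\delta N^{1/2})$ is finite. Summing the geometric series, we find $\beta\leqslant C(N_0)+C\beta\sup_{M>N_0}\epsilon_M^2$, uniformly in $\delta$. Taking $N_0$ large and $\delta\to0$ yields $b_N\lesssim N^{1/8}$.

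By interpolation $u$ is bounded in $L^{48/5}$, so that $|u|^4u$ is bounded in $W^{1,12/11}$. The third bound in \eqref{three} concludes the proof.
\end{proof}

\subsection{Incoming and outgoing waves}

\begin{lemma}\label{inout}
Let $v$ be non-radiating with source $f$, and let $0<\theta<1$. Let $\chi$ be smooth, equal to $0$ for $|y|\leqslant\theta^2$ and to $1$ for $|y|\geqslant\theta$, and put $\chi_\rho:=\chi(\cdot/\rho)$. Then, with suprema in time on both sides, for $\rho>0$ and $\sigma\geqslant0$,
\begin{align}
\sup_{|x|=\rho}|v|&\lesssim_\chi\rho^{-1}\|f\|_1+\|\chi_\rho f\|_1+\|\nabla(\chi_\rho f)\|_{12/11},\label{io1}\\
\|v\|_{H^{\sigma+1/2}(1<|x|<2)}&\lesssim_{\chi,\sigma}\|f\|_1+\|\la y\ra^2\chi f\|_{H^\sigma}.\label{io2}
\end{align}
\end{lemma}

\begin{proof}
Fix $x_0$ with $|x_0|=\rho$, a small $\delta=\delta(\theta)$, and the ball $B=B(x_0,\delta\rho)$. Write $P_N=P_N^++P_N^-$, with symbols supported in $\pm\xi\cdot\hat x_0\geqslant-\delta|\xi|$. By \eqref{duh},
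\[
P_Nv(t)=\sum_\pm\pm\,\ii\int_0^\infty e^{\mp\ii s\Delta}P_N^\pm f(t\pm s)\,\ud s .
\]
If $x\in B$ and $|y|\leqslant\max\{\theta\rho,\delta Ns\}$, then $|x\pm2s\xi-y|\gtrsim\rho+Ns$ on the support of the symbol. At such points the kernel of $e^{\mp\ii s\Delta}P_N^\pm$ is $O(N^3(1+N\rho+N^2s)^{-l})$ for every $l$.

Hence $(1-\chi_\rho)f$ contributes $O(N\la N\rho\ra^{-l}\|f\|_1)$ on $B$. For $\chi_\rho f$ we argue as for \eqref{three}, using the first bound for $N\leqslant1$ and the third for $N>1$. Summation over $N$ gives \eqref{io1}.

For \eqref{io2}, take $1\leqslant\rho\leqslant2$. The frequencies $N\leqslant1$ are controlled by $\|f\|_1$. For $N>1$, let $h$ be a projection of $\chi f$ onto frequencies $\sim N$, so that $\|\la y\ra^2h\|_2\lesssim N^{-\sigma}\|\la y\ra^2\chi f\|_{H^\sigma}$. The part of $h$ in $|y|\leqslant\delta Ns$ is negligible by the kernel bound. The other part has $L^2$-norm $\lesssim\la Ns\ra^{-2}\|\la y\ra^2h\|_2$. Integration in $s$ gives $\|P_Nv\|_{L^2(B)}\lesssim N^{-\sigma-1}$ times the right-hand side of \eqref{io2}. The same argument applies to the derivatives of $P_Nv$, and we sum over $N$.
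\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
The H\"older bound is Lemma \ref{holder}. Let $m(\rho)$ be the supremum of $|u(t,x)|$ over $|x|\geqslant\rho$, over $t$, and over all $u,V$ under consideration. By Lemmas \ref{comp}(ii) and \ref{holder}, $m(\rho)\to0$. For large $\rho$, \eqref{io1} with $\theta=\frac12$ gives $m(\rho)\lesssim\rho^{-1}+m(\rho/4)^3$. Therefore $m(\rho)\lesssim\rho^{-1}$.

Now let $u^\rho(t,x):=\rho\,u(\rho^2t,\rho x)$. This scaling preserves the $L^\infty_tL^1_x$-norm of the source $f^\rho$. Suppose that $u^\rho$ is bounded in $H^\sigma(1<|x|<2)$, uniformly in $t$ and in $\rho\geqslant\rho_\sigma\geqslant R_A$. This holds for $\sigma=0$ with $\rho_0=R_A$.

Apply Moser's product estimate on dyadic annuli, using $|u|\lesssim|x|^{-1}$ and the decay of $V$. It shows that $\|\la y\ra^2\chi f^\rho\|_{H^\sigma}\lesssim1$ for $\rho\geqslant\rho_\sigma/\theta^2$. By \eqref{io2}, the hypothesis then holds with $\sigma+\frac12$ for such $\rho$. With $\theta$ close to $1$ we reach $\sigma=6$ at a radius smaller than $2R_A$, and \eqref{symb} follows.

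If $V\in C_c^k$ we reach $\sigma=k+\frac12$, which bounds $k-2$ space derivatives. The time derivatives are then bounded by the equation.
\end{proof}

\section{A weighted estimate for spherical harmonics}\label{sec:sph}

We denote by $v_\ell(r)\in L^2(S^2)$ the component of degree $\ell$ of $v(r\,\cdot)$, and by $|v_\ell|$ its norm in $L^2(S^2)$. We write $L^p_*$ for $L^p(\ud r/r)$. In this Section all constants are absolute.

\begin{proposition}\label{sph}
Let $v$ be non-radiating with source $f$, let $\nu=\ell+\frac12$, and let $\frac38\leqslant\mu\leqslant\nu-\frac18$. Then
\[
\sup_{t\in\R,\ \rho>0}\big\|r^{\mu+\frac12}|v_\ell(t)|\big\|_{L^{10}_*(\rho,2\rho)}\lesssim\nu^{-\frac1{16}}\sup_{t\in\R}\big\|r^{\mu+\frac52}|f_\ell(t)|\big\|_{L^1_*\cap L^2_*(0,\infty)} .
\]
\end{proposition}

We first choose a Bessel function adapted to the weight $r^\mu$.

\begin{lemma}\label{bessel}
There is $0<\beta\lesssim\nu$ such that $\mathfrak m:=|J_\nu(\beta)|>0$ and:
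\begin{itemize}
\item[(i)] $|J_\nu(\beta r)|\geqslant\mathfrak m/2$ for $|r-1|\leqslant c/\nu$;
\item[(ii)] $e^{-\beta|\mathfrak{Im}\,y|}|J_\nu(\beta y)|\lesssim\mathfrak m|y|^\mu w(|y|)$ for $\mathfrak{Re}\,y>0$.
\end{itemize}
In (ii), either $w=1$ and $\mu\gtrsim\nu^{1/2}$, or $w(r)=\nu^{-1/12}|r^2-1|^{-1/8}$.
\end{lemma}

\begin{proof}
If $\nu\leqslant4$ or $\mu\geqslant\nu^{1/2}$, let $\beta$ maximise $y^{-\mu}|J_\nu(y)|$ over $y>0$. Comparing with $y=\nu$ and using (K4), we get $\beta\lesssim\nu$. By construction $|J_\nu(\beta y)|\leqslant\mathfrak my^\mu$ for $y>0$.

Otherwise let $\beta=\nu$. For $y\leqslant1$ we have $y^{\nu-2\mu}e^{\nu(1-y)}\leqslant e^{4\mu^2/\nu}\leqslant e^4$. So (K4) gives, for $y>0$,
\[
|J_\nu(\nu y)|\lesssim\mathfrak m\min\{1,y^{2\mu}\},\qquad|J_\nu(\nu y)|\lesssim\mathfrak m\,\nu^{-1/6}|y^2-1|^{-1/4}.
\]
Their geometric mean is (ii) for $y>0$. The first of them also gives (ii) with $w=1$.

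The functions $e^{\ii\beta y}y^{-\mu}J_\nu(\beta y)$ and $e^{\ii\beta y}y^{-\mu}J_\nu(\beta y)(y^2-1)^{1/8}$ are bounded and holomorphic in the upper half-plane, and their modulus is even on $\R$. The maximum principle and conjugation extend the bounds to complex $y$. Finally, the bound with $w=1$ and Cauchy's estimate on $|y-1|\lesssim\nu^{-1}$ give (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{sph}]
Let $\mathcal N$ denote the supremum on the right-hand side. Let $Y$ be a normalised spherical harmonic of degree $\ell$, and put $g(x):=r^{-1/2}J_\nu(\beta r)Y(\hat x)$. This is an entire function with $-\Delta g=\beta^2g$.

For $a\in\R$, the function $\psi:=e^{\ii(a+\ii)|x|^2}g$ is Schwartz. By the pseudo-conformal symmetry,
\[
e^{\ii s\Delta}\psi=\lambda^{-3/2}\exp\Big(\frac{\ii(a+\ii)|x|^2-\ii\beta^2s}{\lambda}\Big)\,g\Big(\frac x\lambda\Big),\qquad\lambda:=1+4(a+\ii)s .
\]
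The modulus of the exponential is $\exp(-(r^2+4\beta^2s^2)/|\lambda|^2)$, which is at most $\exp(-\beta|\mathfrak{Im}(r/\lambda)|)$. If $as\geqslant0$, then $|\lambda|^2\geqslant1+16\la a\ra^2s^2$, and Lemma \ref{bessel} gives
\[
|e^{\ii s\Delta}\psi|\lesssim\mathfrak m\,|\lambda|^{-1-\mu}\,r^{\mu-\frac12}\,w(r/|\lambda|)\,|Y| .
\]

We use \eqref{duh} in the time direction for which $as\geqslant0$. We have $\int|\lambda|^{-1-\mu}\ud s\lesssim\la a\ra^{-1}\mu^{-1/2}$. Moreover $|r^2-1|^{-1/8}\in L^2_*+L^\infty_*$, and the norm of this space is dilation invariant. In both cases of Lemma \ref{bessel} we obtain
\[
|\la v(t),\psi\ra|\lesssim\mathfrak m\,\nu^{-1/12}\la a\ra^{-1}\mathcal N .
\]

Consider the $L^2(S^2)$-valued function
\[
\mathcal U(\varsigma):=e^{-\varsigma}\varsigma^{1/4}J_\nu(\beta\sqrt\varsigma)\,v_\ell(t,\sqrt\varsigma)\,\mathbf 1_{\varsigma>0}.
\]
Then $2\la v(t),\psi\ra=\la\widehat{\mathcal U}(a),Y\ra$. As $Y$ is arbitrary, the last bound holds for the norm of $\widehat{\mathcal U}(a)$. Let $I$ be an interval of length $c/\nu$ around $1$. We split at $|a|=\nu$ and use the Hausdorff--Young inequality:
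\[
|I|^{-\frac1{10}}\|\mathcal U\|_{L^{10}(I)}\lesssim\|\widehat{\mathcal U}\|_{L^1(|a|<\nu)}+\nu^{\frac1{10}}\|\widehat{\mathcal U}\|_{L^{10/9}(|a|>\nu)}\lesssim\mathfrak m\,\nu^{-\frac1{12}}\log(2+\nu)\,\mathcal N .
\]

By Lemma \ref{bessel}(i), the $L^{10}$-average of $r^{\mu+1/2}|v_\ell|$ over $|r-1|\leqslant c'/\nu$ is $O(\nu^{-1/16}\mathcal N)$. By scaling the same holds over $|r/\rho-1|\leqslant c'/\nu$ for every $\rho$. A covering argument concludes the proof.
\end{proof}

\section{Confinement of the time spectrum}\label{sec:conf}

In this Section and the next we fix $E>0$ and a real $V_0\in C_c^\infty(\R^3)$, and we take $\Lambda=\|V_0\|_{(10)}+1$. We choose below a radius $R\geqslant4R_A$, depending only on $A,V_0,E$, such that $V_0$ is supported in $|x|<R/2$. For integers $k\geqslant10$ we set
\[
V_k:=V_0+R^{-2}W(\cdot/R),\qquad W:=\varepsilon\sum_{j\geqslant0}W^{j},\qquad\Omega_k:=\{2R<|x|<kR\},
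\]
where $\varepsilon>0$ and the $W^j$ depend on $k$ and are defined as follows. Let $\pi_0:=1$ and $\pi_i:=x_i/r$ for $i=1,2,3$.

\emph{The singular term.} Take distinct points $r_{i,n}\in(2,k)$ such that $\{r_{i,n}\}_n$ is dense for each $i=0,\dots,3$. Take a smooth function $\eta$ on $\R$, positive on $(2,k)$ and zero elsewhere. Put
\[
W^0:=\sum_{i=0}^3\sigma_i(r)\pi_i,\qquad\sigma_i(r):=\eta(r)\sum_{n\geqslant1}2^{-n}(r-r_{i,n})_+^{k+1}.
\]

\emph{The ripples.} Consider triples $(\Gamma,\pi,\varphi)$ of the following kind. The great circle $\Gamma$ ranges over a countable dense family, and $\pi\in\{\pi_0,\dots,\pi_3\}$. The real function $\varphi\in C_c^\infty(2,k)$ ranges over a countable family with dense span and with $\|\varphi\|_{C^{k+1}}\leqslant1$. List them as $(\Gamma_j,\pi^j,\varphi_j)_{j\geqslant1}$, in such a way that each triple occurs infinitely often.

Let $m_j:=4^j$, and let $e,e'$ be an orthonormal basis of the plane of $\Gamma_j$. Let $Y_j$ be the positive multiple of $(\hat x\cdot(e+\ii e'))^{m_j}$ that is normalised in $L^2(S^2)$. Put
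\[
W^j:=m_j^{-3}\,r^{-m_j}\,\varphi_j(r)\,\pi^j\,\mathfrak{Re}\,Y_j .
\]

On the support of $W^j$ we have $r^{-m_j}\leqslant2^{-m_j}$. So $\sum_{j\geqslant1}W^j$ converges in $C^{k+1}$, together with all its angular derivatives. For $j\geqslant1$, $W^j$ only contains degrees $\ell$ with $|\ell-m_j|\leqslant1$. We can therefore fix $\varepsilon$ so small that
\begin{equation}\label{Wsmall}
\|V_k-V_0\|_{(k)}\leqslant k^{-1},\qquad|W_\ell(r)|\leqslant R^{-2}\la\ell\ra^{-3}r^{-\ell-4}.
\end{equation}

We identify $H^\infty$, the space of bounded holomorphic functions on $\C_+=\{\mathfrak{Im}\,z>0\}$, with the space of their boundary values.

\begin{proposition}\label{conf}
If $u\in\K_E(V_k)$, then $u(\cdot,x)\in H^\infty$ for every $x\in\Omega_k$.
\end{proposition}

Let $\chi$ be a smooth cut-off, equal to $0$ for $r\leqslant\frac12$ and to $1$ for $r\geqslant1$, and set
\[
v(t,x):=\chi(x)\,R\,u(R^2t,Rx).
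\]
The part we have removed is bounded in $L^1$, so $v$ is non-radiating. By \eqref{symb}, its source $f$ satisfies
\begin{equation}\label{source}
|f_\ell|\lesssim\la\ell\ra^{-3}\quad(r\leqslant1),\qquad f=R^{-2}|v|^4v+Wv\quad(r\geqslant1),
\end{equation}
with a constant independent of $R$ and $k$. For a scalar function $h(t,r)$ we write
\[
[h]_p:=\sup_t\,\sup_{\rho\geqslant1}\|h(t)\|_{L^p_*(\rho,2\rho)} .
\]

\begin{lemma}\label{weights}
If $R$ is large enough, depending only on $A,V_0,E$, then for all $\ell$
\begin{equation}\label{wb}
\big[r^{\ell+\frac78}|v_\ell|\big]_{10}+\big[r^{\ell+\frac{35}8}|(|v|^4v)_\ell|\big]_2\lesssim\la\ell\ra^{-3-\frac1{16}} .
\end{equation}
\end{lemma}

\begin{proof}
We begin with products. Consider a product of two or five spherical harmonics of degrees $\ell_1\geqslant\ell_2\geqslant\cdots$. It has a component of degree $\ell$ only if $|\ell-\ell_1|\leqslant\sum_{i\geqslant2}\ell_i$. In that case $\ell_1\geqslant\ell/5$, and $\ell\wedge L\leqslant\sum_i\ell_i\wedge L$ for every $L$.

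We estimate the first factor in $L^2(S^2)$ and the others in $L^\infty(S^2)$, at the cost of $\la\ell_i\ra^{1/2}$ each. For $b>\frac52$, the sum over the allowed degrees satisfies
\begin{equation}\label{alg}
\sum\la\ell_1\ra^{-b}\prod_{i\geqslant2}\la\ell_i\ra^{\frac12-b}\lesssim\la\ell\ra^{-b}\sum_{\ell_2,\dots}\Big(1+\sum_{i\geqslant2}\ell_i\Big)\prod_{i\geqslant2}\la\ell_i\ra^{\frac12-b}\lesssim\la\ell\ra^{-b}.
\end{equation}

For integers $L\geqslant0$ let $X_L:=\sup_\ell\la\ell\ra^3[r^{\ell\wedge L+7/8}|v_\ell|]_{10}$. By \eqref{symb}, $X_0\lesssim1$. By \eqref{Wsmall}, \eqref{source}, \eqref{alg} and H\"older's inequality in $r$,
\[
\big[r^{\ell\wedge L+\frac{35}8}|f_\ell|\big]_2\lesssim R^{-2}(X_L^5+X_L)\la\ell\ra^{-3}.
\]

We apply Proposition \ref{sph} with $\mu=\ell\wedge(L+1)+\frac38$. Since $\mu+\frac52\leqslant\ell\wedge L+\frac{35}8-\frac12$, the dyadic pieces of $f_\ell$ are summable. We obtain
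\[
\sup_\ell\,\la\ell\ra^{3+\frac1{16}}\big[r^{\ell\wedge(L+1)+\frac78}|v_\ell|\big]_{10}\leqslant C_1+C_1R^{-2}(X_L^5+X_L).
\]
Here $C_1\geqslant X_0$ is independent of $L$, $R$ and $k$. For large $R$, induction on $L$ bounds the left-hand side by $2C_1$ for all $L$. Taking $L\geqslant\ell$ gives the first estimate in \eqref{wb}. The second follows from \eqref{alg} with $b=3+\frac1{16}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conf}]
Constants may now depend on $k$. Fix $\zeta\in C_c^\infty(0,\infty)$ and one triple $(\Gamma,\pi,\varphi)$. Let $j\to\infty$ along the occurrences of this triple, and write $m=m_j$.

By Poisson's integral, the function $\mathfrak j_m(y):=c_m\int_{-1}^1\cos(y\xi)(1-\xi^2)^m\ud\xi$, normalised by $\mathfrak j_m(0)=1$, is a multiple of $y^{-m-1/2}J_{m+1/2}(y)$. Set
\[
h_m(t,r):=\int\zeta(\omega)e^{-\ii\omega t}\,\mathfrak j_m(\sqrt\omega\,r)\,\ud\omega,\qquad h(t):=\int\zeta(\omega)e^{-\ii\omega t}\,\ud\omega .
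\]
All derivatives of $\mathfrak j_m$ are bounded by $1$, and $\mathfrak j_m\to1$ locally uniformly. Hence $h_m\to h$ locally uniformly. Two integrations by parts and interpolation give $|h_m|\lesssim(\la r\ra/\la t\ra)^{5/4}$.

The function $h_mr^mY_j$ solves the free Schr\"odinger equation with a Schwartz datum. Subtracting the two formulas in \eqref{duh}, we obtain
\begin{equation}\label{orth}
\int_\R\int_{\R^3}f\;\overline{h_m\,r^m\,Y_j}\;\ud x\,\ud t=0 .
\end{equation}

We claim that, apart from $\varepsilon W^jv$, all the terms of $f$ contribute $O(m^{-3-1/16})$ to \eqref{orth}.
\begin{itemize}
\item The region $r\leqslant1$ gives $O(m^{-4})$, by \eqref{source}.
\item The quintic term is handled by \eqref{wb}, because $\frac{35}8>3+\frac54$.
\item The term $W^0v$ only involves $v_\ell$ with $|\ell-m|\leqslant1$, and \eqref{wb} applies.
\item For $1\leqslant i\neq j$, the term $W^iv$ only involves $v_\ell$ with $|m-m_i|-1\leqslant\ell\leqslant m+m_i+1$. There are $O(m_i)$ such degrees, and they satisfy $\ell\geqslant m/2$ and $m-m_i\leqslant\ell+1$. Since $|W^i|\lesssim m_i^{-5/2}r^{-m_i}$, the contribution is $O(m_i^{-3/2}m^{-3-1/16})$. This is summable in $i$.
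\end{itemize}
Multiplying \eqref{orth} by $m^3$, we conclude that
\[
\int_\R\int_{\R^3}\varphi(r)\,\pi\,v\,\overline{h_m}\;(\mathfrak{Re}\,Y_j)\,\overline{Y_j}\;\ud x\,\ud t\longrightarrow0 .
\]

Now $2(\mathfrak{Re}\,Y_j)\overline{Y_j}=|Y_j|^2+\overline{Y_j}^{\,2}$. As measures on $S^2$, the first term converges weakly to the normalised arc length on $\Gamma$. The second converges weakly to zero, being a harmonic of degree $2m$ that is bounded in $L^1$.

Consider the continuous function $v^h(x):=\int v(t,x)\overline{h(t)}\,\ud t$. Since the triple is arbitrary, for $2<r<k$ each of the functions $\pi_i\,v^h(r\,\cdot)$ has zero integral over every great circle. By Funk's theorem their even parts vanish. The case $i=0$ shows that $v^h$ is odd on each such sphere, and the cases $i\geqslant1$ then show that $v^h=0$ there.

Thus, for $x\in\Omega_k$, the bounded function $u(\cdot,x)$ contains no oscillation $e^{-\ii\omega t}$ with $\omega>0$. This is equivalent to $u(\cdot,x)\in H^\infty$.
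\end{proof}

\section{Zeros in complex time}\label{sec:zeros}

Let $u\in\K_E(V_k)$, and write $V=V_k$ and $g:=|u|^4u$. In $\Omega_k$ we have $A=0$ and
\begin{equation}\label{hol}
\ii\,\partial_tu+\Delta u-Vu=g .
\end{equation}
So $g(\cdot,x)\in H^\infty$ as well. We extend $u$ and $g$ to $z\in\C_+$ by the Poisson integral. This preserves \eqref{hol} and the bounds on derivatives.

\begin{proposition}\label{zeros}
Let $x\in\Omega_k$ with $u(\cdot,x)\not\equiv0$.
\begin{itemize}
\item[(i)] The function $g/u^2$ is holomorphic in $\C_+$.
\item[(ii)] One has $|u|^{4j}u\,(\cdot,x)\in H^\infty$ for all integers $0\leqslant j\leqslant\frac k8-1$.
\end{itemize}
\end{proposition}

\subsection{Absence of poles}
We denote by $\cC^n$ the local class of functions all of whose derivatives in $z$ and in the angles have $n$ continuous derivatives in $r$. It is stable under products, compositions and the implicit function theorem. We write $a\equiv b$ if $a-b\in\cC^{k+1}$.

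We have $V\in\cC^k$ and $V\equiv\sum_i\varsigma_i\pi_i$, where $\varsigma_i(r):=\varepsilon R^{-2}\sigma_i(r/R)$. The derivative $\varsigma_i^{(k)}$ has corners exactly at the points $Rr_{i,n}$. Therefore, on any open subset of $\Omega_k$,
\begin{equation}\label{rough}
f_0,\dots,f_3\in\cC^{k+1}\ \text{ and }\ \sum_i\varsigma_if_i\equiv0\quad\Longrightarrow\quad f_0=\dots=f_3=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{zeros}(i)]
\emph{Step 1: the conjugate equation.} Let $\Phi:=g/u$ and $P:=g/u^3$. These are meromorphic in $z$, with boundary values $|u|^4$ and $\bar u^2$. On the real axis, where $u\neq0$, the equation for $\bar u$ gives
\[
-2\ii P\,\partial_tP+2P\Delta P-\nabla P\cdot\nabla P=4(V+\Phi)P^2 .
\]
After multiplication by $u^8$ this is an identity between $H^\infty$-functions, so it holds in $\C_+$. Away from the zeros of $ug$, a local branch $\widetilde u$ of $\sqrt P$ therefore satisfies
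\begin{equation}\label{pair}
(\ii\partial_z+\Delta)u=(V+\Phi)u,\qquad(-\ii\partial_z+\Delta)\widetilde u=(V+\Phi)\widetilde u,\qquad\Phi=u^2\widetilde u^2 .
\end{equation}

By \eqref{wb}, $u_\ell$ is exponentially small in $\ell$ on $\Omega_k$. Interpolating with \eqref{symb}, we get $u,g\in\cC^3$. Solving \eqref{pair} for the second radial derivatives and iterating, we find $u,\widetilde u\in\cC^{k+2}$, as well as $\partial_r^2u\equiv Vu$ and $\partial_r^2\widetilde u\equiv V\widetilde u$. Since $g=u^3\widetilde u^2$,
\begin{equation}\label{five}
u,g\in\cC^{k+2},\qquad\partial_r^2u\equiv Vu,\qquad\partial_r^2g\equiv5Vg .
\end{equation}
By Cauchy's formula in $z$, \eqref{five} also holds across the zeros.

\emph{Step 2: poles are characteristic.} Suppose that $g/u^2$ has a pole, for some $x$, in a disc $\mathcal D\Subset\C_+$ on whose boundary $ug\neq0$. This means that $\oint_{\partial\mathcal D}z^lg/u^2\,\ud z\neq0$ for some $l\geqslant0$, so it persists for nearby $x$.

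Among those $x$, choose one at which $ug$ has the largest number of distinct zeros in $\mathcal D$. Near this point no zero can split. Hence, on an open set of $x$ and near a suitable zero $z=\tau(x)$,
\[
u=\phi^q\,a,\qquad g=\phi^n\,c,\qquad\phi:=z-\tau(x),\qquad0\leqslant n<2q,
\]
with $a$ and $c$ non-vanishing. As $\tau$ is a simple zero of $\partial_z^{q-1}u$, we have $\tau\in\cC^{k+2}$.

Write $\widetilde u=\phi^{-p}b$, where $2p=3q-n$ and $b\neq0$, and set $\kappa:=\nabla\tau\cdot\nabla\tau$. The two equations in \eqref{pair} give
\[
\Phi=q(q-1)\kappa\,\phi^{-2}+O(\phi^{-1})=p(p+1)\kappa\,\phi^{-2}+O(\phi^{-1}).
\]
Suppose $\kappa\neq0$ at some point. Then $p=q-1$ or $p=-q$, so $n\geqslant q+2$ and $\Phi$ is bounded near $\tau$. This forces $q=1$, which contradicts $n<2q$. Hence $\kappa=0$ identically.

\emph{Step 3: there are no characteristic zeros.} Expand $u=\sum_{l\geqslant q}a_l\phi^l$ and $g=\sum_{l\geqslant0}g_l\phi^l$. The coefficients belong to $\cC^{k+2}$, and $a_q\neq0$. With $\mathcal T:=\ii-\Delta\tau-2\nabla\tau\cdot\nabla$, equation \eqref{hol} and $\kappa=0$ give
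\begin{equation}\label{transp}
q\,\mathcal Ta_q=g_{q-1},\qquad(q+1)\,\mathcal Ta_{q+1}+\Delta a_q-Va_q=g_q .
\end{equation}

Suppose first that $\partial_r\tau\neq0$ on an open set. The equation $\kappa=0$ expresses $\partial_r\tau$ smoothly in terms of angular derivatives of $\tau$, so $\tau$ is smooth by iteration. The first equation in \eqref{transp} can be solved for $\partial_ra_q$, whence $a_q\in\cC^{k+3}$. The second then gives $Va_q\equiv0$, which contradicts \eqref{rough}.

Therefore $\tau$ depends only on $\hat x$. Then $\mathcal T$ has smooth coefficients and contains no radial derivative. Moreover \eqref{five} passes to the coefficients: $\partial_r^2a_q\equiv Va_q$ and $\partial_r^2g_{q-1}\equiv5Vg_{q-1}$. Applying $\partial_r^2$ to the first equation in \eqref{transp}, we find
\[
5Vg_{q-1}\equiv q\,\mathcal T(Va_q)=Vg_{q-1}-2q\,(\nabla\tau\cdot\nabla V)\,a_q .
\]
By \eqref{rough}, $2\pi_ig_{q-1}+q\,a_q\nabla\tau\cdot\nabla\pi_i=0$ for $i=0,\dots,3$. The case $i=0$ gives $g_{q-1}=0$, and the others then give $\nabla\tau=0$. Now \eqref{transp} reads $\ii\,q\,a_q=0$, a contradiction.
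\end{proof}

\subsection{Singular inner factors}
By (i), $\Phi$ is holomorphic. It might still be unbounded near the real axis or at infinity. We control this by an elementary inequality of higher order Glaeser type (compare \cite{GG}).

\begin{lemma}\label{glaeser}
Let $m\geqslant3$, and let $y$ be a complex $C^m$-function on a compact interval $I$. Then
\[
\int_{\{y\neq0\}}\big(|y'/y|+|y''/y|\big)^{1/4}\,|y|^{1/m}\leqslant C(m,I,\|y\|_{C^m}).
\]
\end{lemma}

\begin{proof}
For dyadic $\delta\lesssim1$, divide $I$ into intervals of length $h\simeq\delta^{1/m}$. We choose $h$ so that on each of them a Taylor polynomial $T$ of degree less than $m$ satisfies $|y-T|\leqslant\delta/2$ and $|y^{(l)}-T^{(l)}|\lesssim\delta h^{-l}$ for $l=1,2$. If $\xi_i$ are the roots of $T$, then where $\delta<|y|\leqslant2\delta$ we have
\[
|y'/y|+|y''/y|\lesssim\Big(h^{-1}+\sum_i|x-\xi_i|^{-1}\Big)^2 .
\]
The fourth root of the right-hand side has integral $O(h^{1/2})$ on each interval. The set $\{\delta<|y|\leqslant2\delta\}$ thus contributes $O(h^{-1/2}\delta^{1/m})=O(\delta^{1/(2m)})$, which is summable.
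\end{proof}

\begin{proof}[Proof of Proposition \ref{zeros}(ii)]
Let $j\geqslant1$, $\theta:=1/(4j)$, and $G:=\Phi^ju$. By (i), $G$ is holomorphic in $z$, and its boundary value is $|u|^{4j}u$. By \eqref{hol}, $\Phi=(\ii\partial_tu+\Delta u)/u-V$.

By Proposition \ref{decay}, $u(t+\ii s,x)$ is bounded in $C^{4j}$ as a function of $(t,x)$, uniformly in $s$. We apply Lemma \ref{glaeser} with $m=4j$ in each of the four variables. For every compact cube $\mathcal Q\subset\Omega_k$ this gives
\[
\sup_{s>0,\ t_0\in\R}\int_{t_0}^{t_0+1}\!\!\int_{\mathcal Q}|G(t+\ii s,x)|^\theta\,\ud x\,\ud t<\infty .
\]

Two facts follow for a.e.\ $x$. First, $|G|^\theta\la z\ra^{-3}$ is integrable on $\C_+$. By subharmonicity, $G$ grows at most polynomially in each half-plane $\mathfrak{Im}\,z\geqslant s>0$, and so $|G|^\theta$ is dominated there by its Poisson integral. Second, by Fatou's lemma, $\int|G(t+\ii s,x)|^\theta\la t\ra^{-2}\ud t$ is bounded along a sequence $s\to0$.

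Hence $|G|^\theta$ has a harmonic majorant in $\C_+$. Since the boundary values of $G$ are bounded, Smirnov's theorem \cite[Chapter II]{Garnett} gives $G(\cdot,x)\in H^\infty$. This extends to every $x$ by continuity, because $H^\infty$ is weak-$*$ closed.
\end{proof}

\section{Proof of the main Theorems}\label{sec:proof}

We first remove the perturbation. Recall that $R$ does not depend on $k$.

\begin{proposition}\label{rigid}
Let $u_k\in\K_E(V_k)$, and let $u\in\K_E(V_0)$ be the limit of a subsequence, as in Lemma \ref{comp}(i). Then $u(t)=e^{-\ii\omega t}u(0)$ for some $\omega\leqslant0$.
\end{proposition}

\begin{proof}
By Proposition \ref{decay}, the convergence is bounded and locally uniform. Fix $|x|>2R$ with $u(\cdot,x)\not\equiv0$. The conclusions of Proposition \ref{zeros} pass to the limit. For (i) we use contour integrals and the locally uniform convergence of the extensions.

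Thus $\Phi^ju\in H^\infty$ for \emph{every} $j$, with norm at most $C^{j+1}$. Taking $j$-th roots shows that $\Phi$ is bounded. Its boundary values $|u|^4$ are real, so $\Phi$ is a positive constant. Since $g/u^2=\Phi/u$ is holomorphic, $u(\cdot,x)$ has no zeros in $\C_+$.

So $u(\cdot,x)$ is a multiple of an inner function without zeros that is continuous up to the real axis. By the canonical factorisation \cite[Chapter II]{Garnett},
\[
u(t,x)=Q(x)\,e^{-\ii\omega(x)t},\qquad\omega(x)\leqslant0 .
\]

As $\nabla u$ is bounded for $|x|>2R$, the function $\omega$ is locally constant on $\{Q\neq0\}$. Let $\omega_1$ be one of its values. The time average of $e^{\ii\omega_1t}u$ is $Q_1:=Q\,\mathbf 1_{\{\omega=\omega_1\}}$, and it solves $-\Delta Q_1+|Q|^4Q_1=\omega_1Q_1$ in $|x|>2R$. If $\omega$ took another value, $Q_1$ would vanish on an open set, contradicting elliptic unique continuation. Hence $u=e^{-\ii\omega t}Q$ in $|x|>2R$ with a single $\omega\leqslant0$.

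For $h\in\R$, the function $d(t):=e^{-\la t\ra}\big(u(t+h)-e^{-\ii\omega h}u(t)\big)$ belongs to $L^2(\R,H^1)$ and vanishes for $|x|>2R$. As $u$ is bounded, $|(\ii\partial_t+\Delta)d|\lesssim|d|+|\nabla d|$.

Take $|x_0|=3R$ and $\psi:=\lambda|x-x_0|^2$. The commutator of the symmetric and antisymmetric parts of $e^\psi(\ii\partial_t+\Delta)e^{-\psi}$ is $-8\lambda\Delta+32\lambda^3|x-x_0|^2$. After mollification, this gives the classical Carleman inequality
\[
\lambda\|e^\psi\nabla d\|_{L^2(\R^4)}^2+\lambda^3\|e^\psi d\|_{L^2(\R^4)}^2\lesssim\|e^\psi(\ii\partial_t+\Delta)d\|^2_{L^2(\R^4)} .
\]
For large $\lambda$ it forces $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define
\[
\mathfrak d(u):=\inf_{\omega\leqslant0}\big\|e^{-|t|-|x|}\big(u(t,x)-e^{-\ii\omega t}u(0,x)\big)\big\|_{L^2(\R^4)} .
\]
This quantity is continuous under the convergence of Lemma \ref{comp}(i). It vanishes on a solution exactly when the solution is a solitary wave; note that a minimising sequence $\omega\to-\infty$ would give $u=0$.

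For positive integers $E,n$, let $\mathcal F_{E,n}$ be the set of $V\in\mathcal S$ for which some $u\in\K_E(V)$ has $\mathfrak d(u)\geqslant1/n$. By Lemma \ref{comp}(i) it is closed. Suppose that it has an interior point. Then it contains a neighbourhood $\{\|V-V_0\|_{(l)}<\delta\}$ of some $V_0\in C_c^\infty$.

By \eqref{Wsmall}, for large $k$ the mollifications of $V_k$ lie in this neighbourhood. Lemma \ref{comp}(i) then provides $u_k\in\K_E(V_k)$ with $\mathfrak d(u_k)\geqslant1/n$. A subsequential limit of $(u_k)_k$ contradicts Proposition \ref{rigid}.

By Baire's theorem, $\mathcal G_A:=\mathcal S\setminus\bigcup_{E,n}\mathcal F_{E,n}$ is a dense $G_\delta$ set. For $V\in\mathcal G_A$, every non-radiating solution is a solitary wave.

Now let $V\in\mathcal G_A$, let $u$ be a solution, and let $t_n\to+\infty$. By Lemma \ref{comp}(i), along a subsequence $u(t_n)\rightharpoonup Q\in\mathcal B$. We claim that
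\[
N_n^{-1/2}P_{N_n}\big(u(t_n)-Q\big)(x_n)\to0
\]
for all sequences $N_n$ and $x_n$. If $N_n\to0$, this follows from the $L^2$-bound. If $N_n\to\infty$, it follows from Lemma \ref{bubble}. If $N_n$ is constant, it follows from the weak convergence when $x_n$ is bounded, and from Lemma \ref{comp}(ii) when $|x_n|\to\infty$.

By (K3) with $p=2$, $u(t_n)\to Q$ in $L^6$. By interpolation, the convergence holds in $L^p$ for $2<p\leqslant6$. The argument for $t\to-\infty$ is the same, with the time directions exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scat}]
Testing \eqref{Q} against $Q$ shows that $\mathcal B=\{0\}$. Hence $\|u(t)\|_6\to0$ by Theorem \ref{main}.

By coercivity, $H$ has no negative spectrum, and zero is neither an eigenvalue nor a resonance. There are no positive eigenvalues \cite{KoT}. Under these conditions, and for potentials as in our setting, $e^{-\ii tH}$ satisfies all non-endpoint Strichartz estimates globally in time \cite[Theorem 1]{EGS}. The operators $(H+1)^{\pm1/2}$ are pseudo-differential of order $\pm1$, so these estimates also hold with one derivative.

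On $[T,T']$ let $X$ be the norm of $u$ in $L^{10/3}_tW^{1,10/3}_x\cap L^6_tW^{1,18/7}_x$. Since $W^{1,18/7}\subset L^{18}$, interpolation gives $\|u\|_{L^{10}_{t,x}}\lesssim\|u\|_{L^\infty_tL^6_x}^{2/5}X^{3/5}$. Therefore
\[
X\lesssim1+\big\||u|^4u\big\|_{L^{10/7}_tW^{1,10/7}_x}\lesssim1+\sup_{t\geqslant T}\|u(t)\|_6^{8/5}\,X^{17/5}.
\]
For large $T$, a continuity argument bounds $X$ uniformly in $T'$. Then $e^{\ii tH}u(t)$ converges in $H^1$ as $t\to+\infty$, and likewise as $t\to-\infty$.
\end{proof}

\end{document}
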